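\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\dd}{\mathrm{d}}

\title{Grauert tubes of compact Lie groups and Ramadanov's conjecture for the Szeg\H{o} kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a compact connected Lie group. We sum the isotypical components of the Szeg\H{o} kernel of a Grauert tube in the complexification of $G$, taken for the half-form measure, and prove that its logarithmic term vanishes exactly when $\dim G$ is $1$ or $3$. It follows that Ramadanov's conjecture for the Szeg\H{o} kernel fails for bounded domains in $\C^3$. We also prove that every Grauert tube of $SU(2)$ is biholomorphic to a domain in $\C^3$. This yields counterexamples with simply connected boundary, and completes the Morimoto--Nagano classification of compact simply connected homogeneous hypersurfaces in $\C^n$.
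\end{abstract}

\section{Introduction}

Throughout, $G$ is a compact connected Lie group of dimension $d\ge 1$, and $\langle\cdot,\cdot\rangle$ is an $\Ad$-invariant scalar product on its Lie algebra $\g$. Each point of the complexification $\tilde G$ has a unique polar decomposition
\begin{equation}\label{eqn:polar}
x=g\,\exp(\imath\,\xi)\qquad (g\in G,\ \xi\in\g).
\end{equation}
By a theorem of Sz\H{o}ke \cite{szo}, this identifies $\tilde G$ with the tangent bundle of $G$, endowed with its adapted complex structure. In particular, $\rho(x):=|\xi|^2$ is real-analytic and strictly plurisubharmonic. For $\tau>0$, the \textit{Grauert tube} and its boundary are
$$
\Omega^\tau:=\{\rho<\tau^2\},\qquad X^\tau:=\{\rho=\tau^2\}.
$$

Our subject is the singularity of the Szeg\H{o} kernel of $\Omega^\tau$ at the boundary. We first recall the general problem to which it is relevant.

Let $\Omega$ be a relatively compact, smoothly bounded, strictly pseudoconvex domain in a complex $n$-manifold. Let $\varrho$ be a defining function, positive on $\Omega$, and let $\sigma$ be a smooth positive measure on $\partial\Omega$. The Hardy space is the closure in $L^2(\sigma)$ of the functions holomorphic near $\overline\Omega$. Its reproducing kernel $\Pi$ is the Szeg\H{o} kernel. By the work of Fefferman \cite{f74} and of Boutet de Monvel and Sj\"ostrand \cite{bs},
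$$
\Pi(x,x)=\frac{\varphi(x)}{\varrho(x)^{n}}+\psi(x)\,\log\varrho(x),
\qquad \varphi,\psi\in\mathcal{C}^\infty(\overline\Omega).
$$
The Bergman kernel has a similar expansion, with $n+1$ in place of $n$.

\begin{defn}
We say that $\Pi$ \textit{has no logarithmic term} if $\psi$ vanishes to infinite order along $\partial\Omega$. Equivalently, $\varrho(x)^n\,\Pi(x,x)$ extends smoothly to $\overline\Omega$.
\end{defn}

Ramadanov \cite{ram} conjectured that, among bounded strictly pseudoconvex domains in $\C^n$, the absence of a logarithmic term in the Bergman kernel characterizes the ball. Because of the examples of Burns and Shnider \cite{bush}, one either assumes that $\partial\Omega$ is simply connected, or asks only that it be \textit{spherical}, that is, locally CR equivalent to $S^{2n-1}$. In this form the conjecture holds for $n=2$ (see \cite{gr}, \cite{bdm}, \cite{nak}). Partial results in higher dimension are in \cite{hir} and \cite{lt}.

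The conjecture has a counterpart for the Szeg\H{o} kernel (see \cite{ez}, and \cite{hkn} for the logarithmic term when $n=2$). The natural measure here is Fefferman's \cite{f79}, which we recall in \S\ref{sctn:fefferman}. The statement is:
\begin{quote}
(R) \textit{If the Szeg\H{o} kernel of a bounded, smooth, strictly pseudoconvex domain $\Omega\subset\C^n$ has no logarithmic term, then $\partial\Omega$ is spherical.}
\end{quote}
Engli\v{s} and Zhang \cite{ez} showed that both versions fail if $\C^n$ is replaced by an arbitrary complex manifold; see also \cite{lmz}. Their examples are disc bundles over compact homogeneous K\"ahler manifolds. These contain compact complex submanifolds of positive dimension, so they are not Stein and do not embed in $\C^n$. To the best of our knowledge, (R) has remained open for domains in $\C^n$, and also for domains in Stein manifolds. We shall see that it is false.

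The method comes from Gallivanone and Paoletti \cite{gp}. They split the Szeg\H{o} kernel of $X^\tau$ into Peter--Weyl components, and use the Kirillov character formula to study these along a ray of weights. We use the same two tools, but we sum over all the weights. The coadjoint orbits then fill up the Lie algebra, and the sum reduces to a Euclidean integral. To state this, let $R_+$ be a set of positive roots for a maximal torus with Lie algebra $\ft$.

\begin{defn}\label{defn:measure}
Let $\dd g$ be the Haar probability measure on $G$, and $\dd\omega$ the rotation invariant probability measure on the unit sphere $S(\g)$.
\begin{enumerate}
\item $j:\g\rightarrow(0,+\infty)$ is the $\Ad$-invariant real-analytic function such that
$$
j(\xi)=\prod_{\alpha\in R_+}\frac{\sinh\langle\alpha,\xi\rangle}{\langle\alpha,\xi\rangle}\qquad(\xi\in\ft).
$$
\item The \textit{half-form measure} $\sigma^\tau$ on $X^\tau$ is given by
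$$
\int_{X^\tau}f\,\dd\sigma^\tau:=\int_G\int_{S(\g)}f\big(g\,\exp(\imath\,\tau\,\omega)\big)\,j(\tau\,\omega)\,\dd\omega\,\dd g.
$$
We denote by $\Pi^\tau$ the Szeg\H{o} kernel of $(\Omega^\tau,\sigma^\tau)$.
\item For a unit vector $\omega_0\in\g$, $s\in\R$ and $|u|<1$, we set
$$
N(s):=\int_{S(\g)}e^{s\,\langle\omega_0,\omega\rangle}\,\dd\omega,\qquad
k_d(u):=\int_0^{+\infty}\frac{N(u\,r)}{N(r)}\,r^{d-1}\,\dd r.
$$
Both functions depend only on $d$.
\end{enumerate}
\end{defn}

The weight $j$ is the half-form correction in Hall's quantization of $T^*G$ \cite{hall}. If $G$ is a torus or $SU(2)$, it is constant on spheres.

\begin{thm}\label{thm:flat model}
There exist $C>0$ and $E\in\mathcal{C}^\infty(\overline{\Omega^\tau})$ such that, for $x\in\Omega^\tau$ as in (\ref{eqn:polar}),
$$
\Pi^\tau(x,x)=\frac{C}{j(\xi)}\;k_d\!\left(\frac{|\xi|}{\tau}\right)+E(x).
$$
\end{thm}

Thus the presence of a logarithmic term depends on the dimension alone.

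\begin{thm}\label{thm:log term}
For every $G$ and every $\tau>0$, the kernel $\Pi^\tau$ has no logarithmic term if and only if $d=1$ or $d=3$.
\end{thm}

For $d=3$ this already gives examples in Stein manifolds. The tubes of the $3$-torus lie in $(\C^*)^3\subset\C^3$. Those of $SU(2)$ lie in $SL_2(\C)$, and whether they can be placed in $\C^3$ is a second open problem. Set
$$
M^n_t:=\Big\{z\in\C^{n+1}\,:\,\textstyle\sum_i z_i^2=1,\ \sum_i|z_i|^2=t\Big\}\qquad(t>1).
$$
For $n=3$ these are the hypersurfaces $X^\tau$ of $SU(2)$. In 1963, Morimoto and Nagano \cite{mn} considered compact, connected, simply connected real-analytic hypersurfaces of $\C^n$, $n\ge2$, on which a Lie group acts transitively by CR automorphisms. They proved that any such hypersurface is CR equivalent to $S^{2n-1}$, or else to some $M^n_t$ with $n\in\{3,7\}$. They did not decide which of the $M^n_t$ occur.

Isaev \cite{is13} proved that no $M^7_t$ embeds in $\C^7$. Starting from the totally real $3$-sphere of Ahern and Rudin \cite{ar}, he embedded $M^3_t$ in $\C^3$ for $t$ close to $1$. The best result we know of is in \cite{is21}: $M^3_t$ embeds for $1<t<\sqrt5/2$, and immerses for every $t$. We remove the restriction on $t$.

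\begin{thm}\label{thm:embedding}
Every relatively compact open subset of $SL_2(\C)$ is biholomorphic to a bounded open subset of $\C^3$.
\end{thm}

\subsection{Applications}

The first application disproves (R).

\begin{thm}\label{thm:ramadanov}
For every $\tau>0$, each of the following is a bounded strictly pseudoconvex domain in $\C^3$ with connected real-analytic boundary. Its Szeg\H{o} kernel for Fefferman's measure has no logarithmic term, and its boundary is spherical at no point.
\begin{enumerate}
\item The Reinhardt domain
$$
\left\{z\in(\C^*)^3\,:\,(\log|z_1|)^2+(\log|z_2|)^2+(\log|z_3|)^2<\tau^2\right\}.
$$
\item The image of the tube $\Omega^\tau$ of $SU(2)$ under any injective holomorphic map from a larger tube to $\C^3$. Such maps exist, and the boundary of the image is simply connected.
\end{enumerate}
\end{thm}

The second application completes the classification of \cite{mn}.

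\begin{thm}\label{thm:morimoto nagano}
Up to CR equivalence, the compact, connected, simply connected homogeneous real-analytic hypersurfaces of $\C^n$, $n\ge2$, are exactly the sphere $S^{2n-1}$ and, when $n=3$, the $M^3_t$ for all $t>1$.
\end{thm}

We end the introduction by stating what is not proved here. Ramadanov's conjecture for the Bergman kernel is not settled by these examples: as shown in \S\ref{sctn:example}, the Bergman kernels of the tubes of $SU(2)$ do have a logarithmic term. We have no counterexample to (R) in dimension $n\ge4$. Finally, we do not decide whether the whole of $SL_2(\C)$ is biholomorphic to a domain in $\C^3$.

\section{Notation}

We identify $\g$ and $\ft$ with their duals by the scalar product. A weight $\lambda\in\ft$ corresponds to the character $\exp(\xi)\mapsto e^{\imath\langle\lambda,\xi\rangle}$ of the maximal torus. The letter $C$ denotes positive constants that may change from line to line.

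\begin{enumerate}
\item $\Lambda\subset\ft$: the lattice of characters of the maximal torus; $\Lambda_+$: its dominant elements.
\item $W$: the Weyl group; $\delta$: the half-sum of the positive roots.
\item $\pi^\lambda$: the irreducible unitary representation of highest weight $\lambda\in\Lambda_+$, extended holomorphically to $\tilde G$; $\pi^\lambda_{pq}$: its matrix elements in an orthonormal basis.
\item $\chi_\lambda$ and $d_\lambda$: the character and the dimension of $\pi^\lambda$.
\item $\varpi(\mu):=\prod_{\alpha\in R_+}\langle\mu,\alpha\rangle/\langle\delta,\alpha\rangle$, so that $d_\lambda=\varpi(\lambda+\delta)$.
\end{enumerate}

\section{An example}\label{sctn:example}

For $G=SU(2)$, Theorem \ref{thm:log term} can be checked by hand. Normalize the scalar product so that $\xi\in\g$ has eigenvalues $\pm\imath\,|\xi|$, and put $s:=2\,|\xi|$. Then $\mathrm{trace}(x^*x)=2\cosh s$. The linear map
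$$
z\mapsto\begin{pmatrix}z_1+\imath z_2&z_3+\imath z_4\\-z_3+\imath z_4&z_1-\imath z_2\end{pmatrix}
$$
identifies the quadric $\{\sum_i z_i^2=1\}$ with $SL_2(\C)$, and $M^3_t$ with $X^\tau$ for $t=\cosh 2\tau$.

The group $G\times G$ acts transitively on $X^\tau$. For the invariant probability measure, the matrix elements of the $m$-dimensional irreducible representation are orthogonal and have equal norms. The sum of their squared moduli at $x$ is $\sinh(ms)/\sinh s$. Therefore the Szeg\H{o} kernel is
$$
\Pi(x,x)=\frac{\sinh 2\tau}{\sinh s}\,\sum_{m\ge1}m^2\,\frac{\sinh (ms)}{\sinh (2m\tau)}.
$$
Put $q:=e^{s-2\tau}$. Uniformly for complex $s$ near $2\tau$, the last quotient equals $q^m+O(e^{-2m\tau})$. Hence, modulo a function that is analytic across $X^\tau$,
$$
\Pi(x,x)\equiv\frac{\sinh 2\tau}{\sinh s}\cdot\frac{q\,(1+q)}{(1-q)^3}.
$$
There is a pole of order three and no logarithm.

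The Bergman kernel behaves differently. The Haar measure of $SL_2(\C)$ has radial part $\sinh^2 s\,\dd s$, so $\sinh(2m\tau)$ is replaced by $\int_0^{2\tau}\sinh(mu)\sinh u\,\dd u$. For large $m$, up to a constant factor and an exponentially small error, the general term becomes
$$
\frac{m^2\,(m^2-1)}{m-\coth 2\tau}\;q^m.
$$
In the expansion of this fraction in powers of $m$, the coefficient of $1/m$ is $\coth^2 2\tau\,(\coth^2 2\tau-1)\neq0$. It produces a term in $\log(1-q)$.

\section{Preliminaries}

\subsection{The isotypical components of $\Pi^\tau$}

The Kirillov character formula \cite{kir} states that, for $\xi\in\ft$,
$$
\chi_\lambda(\exp\xi)\,\prod_{\alpha\in R_+}\frac{\sin(\langle\alpha,\xi\rangle/2)}{\langle\alpha,\xi\rangle/2}
=d_\lambda\int_G e^{\imath\,\langle\lambda+\delta,\Ad_g\xi\rangle}\,\dd g.
$$
Both sides are entire in $\xi$. Replacing $\xi$ by $2\imath\,\xi$ and using $\Ad$-invariance, we get
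\begin{equation}\label{eqn:kirillov}
j(\xi)\,\chi_\lambda\big(\exp(2\imath\,\xi)\big)=d_\lambda\int_G e^{-2\,\langle\lambda+\delta,\Ad_g\xi\rangle}\,\dd g\qquad(\xi\in\g).
\end{equation}
The following computation is in the line of \cite{las} and \cite{hall}.

\begin{lem}\label{lem:isotypical}
The $\pi^\lambda_{pq}$ form an orthogonal basis of the Hardy space of $(\Omega^\tau,\sigma^\tau)$, and $\|\pi^\lambda_{pq}\|^2=N(2\tau|\lambda+\delta|)/d_\lambda$. Consequently, for $x\in\Omega^\tau$,
\begin{equation}\label{eqn:series}
\Pi^\tau(x,x)=\frac{1}{j(\xi)}\sum_{\lambda\in\Lambda_+}\frac{d_\lambda^2}{N(2\tau|\lambda+\delta|)}\int_G e^{-2\,\langle\lambda+\delta,\Ad_g\xi\rangle}\,\dd g.
\end{equation}
\end{lem}

\begin{proof}
Let $f$ be holomorphic near $\overline{\Omega^\tau}$, hence on a larger tube. By the Peter--Weyl theorem, $f$ is a uniform limit on $\overline{\Omega^\tau}$ of its averages under left translations against finite combinations of matrix elements. Each average is holomorphic on the larger tube and agrees on $G$ with a finite combination of the $\pi^\lambda_{pq}$. Since $G$ is maximally totally real, the two agree on the whole tube. Thus the $\pi^\lambda_{pq}$ span a dense subspace.

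Next, $\pi^\lambda(x)=\pi^\lambda(g)\,\pi^\lambda(\exp\imath\xi)$, and the second factor is Hermitian. Schur orthogonality gives
$$
\int_G\pi^\lambda_{pq}(g\exp\imath\xi)\,\overline{\pi^{\lambda'}_{p'q'}(g\exp\imath\xi)}\,\dd g
=\frac{\delta_{\lambda\lambda'}\,\delta_{pp'}}{d_\lambda}\,\pi^\lambda_{q'q}(\exp2\imath\xi).
$$
Set $\xi=\tau\omega$ and integrate against the $\Ad$-invariant measure $j(\tau\omega)\,\dd\omega$. By Schur's lemma, the integral of $\pi^\lambda(\exp2\imath\tau\omega)$ is a scalar matrix. By (\ref{eqn:kirillov}), its trace is $d_\lambda\,N(2\tau|\lambda+\delta|)$. This proves the orthogonality and the value of the norms.

Finally, $\sum_{p,q}|\pi^\lambda_{pq}(x)|^2=\chi_\lambda(\exp2\imath\xi)$, so (\ref{eqn:series}) follows from (\ref{eqn:kirillov}).
\end{proof}

\subsection{The function $N$}

The function $N$ is even, entire, and positive on $\R$. It satisfies
\begin{equation}\label{eqn:ode}
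N''+\frac{d-1}{s}\,N'=N,
\end{equation}
and equals $\Gamma(d/2)\,(2/s)^{\nu}\,I_\nu(s)$, where $\nu=d/2-1$ and $I_\nu$ is the modified Bessel function. By \cite[\S7.23]{wat}, as $s\rightarrow+\infty$,
\begin{equation}\label{eqn:asymptotics N}
N(s)\sim C\,e^{s}\,s^{-(d-1)/2}\,A(s),\qquad A(s):=\sum_{l\ge0}A_l\,s^{-l},
\end{equation}
where
\begin{equation}\label{eqn:coefficients}
A_0=1,\qquad A_l=\frac{(2l-1)^2-(d-2)^2}{8\,l}\;A_{l-1}.
\end{equation}
The expansion of $e^{-s}N(s)$ may be differentiated term by term. Note that $A$ is a polynomial in $1/s$ if $d$ is odd, and a divergent series if $d$ is even.

\subsection{Fefferman's measure}\label{sctn:fefferman}

Let $\Omega$ be a strictly pseudoconvex domain in a complex $n$-manifold that carries a nowhere vanishing holomorphic $n$-form $\Theta$. In local coordinates with $\Theta=\dd z_1\wedge\cdots\wedge\dd z_n$, Fefferman's measure on $\partial\Omega$ is, up to a constant factor,
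$$
\sigma_\Theta:=\left|\det\begin{pmatrix}\varrho&\varrho_{\bar k}\\ \varrho_{i}&\varrho_{i\bar k}\end{pmatrix}\right|^{\frac{1}{n+1}}\frac{\dd S}{|\dd\varrho|},
$$
where $\dd S$ is the Euclidean surface measure. It depends neither on $\varrho$ nor on the choice of such coordinates. If $h$ is holomorphic and nowhere zero, the chain rule gives
\begin{equation}\label{eqn:transformation}
\sigma_{h\Theta}=|h|^{\frac{2n}{n+1}}\,\sigma_\Theta.
\end{equation}
For domains in $\C^n$ one takes the standard form $\Theta$.

\begin{lem}\label{lem:fefferman}
Let $G$ be a torus or $SU(2)$, and let $\Theta$ be a biinvariant holomorphic volume form on $\tilde G$. Then $\sigma_\Theta$ is a constant multiple of $\sigma^\tau$.
\end{lem}

\begin{proof}
For $SU(2)$, both measures are invariant under the transitive action of $G\times G$. For a torus, lift them to the tube $\{|\Im\zeta|=\tau\}\subset\C^d$. Both lifts are invariant under the real Euclidean motions, which act transitively on it.
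\end{proof}

\section{Proofs of the Theorems}

\subsection{Proof of Theorem \ref{thm:flat model}}

\subsubsection{From sums to integrals}

The combination of the Kirillov formula with Poisson summation is familiar from the wrapping map of Dooley and Wildberger \cite{dw}. Here we need an estimate that is uniform up to the boundary of the tube.

\begin{prop}\label{prop:poisson}
Let $p$ be a polynomial on $\ft$, let $\beta\in\ft$, and let $V$ be the covolume of $\Lambda$. For $y\in\g$ with $|y|<\tau$, set
$$
f_y(\mu):=\frac{p(\mu)\,e^{-2\langle\mu,y\rangle}}{N(2\tau|\mu|)}\qquad(\mu\in\ft).
$$
Then the function
$$
y\mapsto\sum_{\mu\in\Lambda+\beta}f_y(\mu)-\frac1V\int_\ft f_y(\mu)\,\dd\mu
$$
extends smoothly to the closed ball $|y|\le\tau$.
\end{prop}

\begin{proof}
It suffices to show that every derivative of this function is bounded on the open ball. Differentiating in $y$ only changes the polynomial $p$. So it suffices to bound the function itself, for every $p$.

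Set $\phi(\mu):=\tau\,|\mu|+\langle\mu,y\rangle\ge0$, and let $y'$ be the orthogonal projection of $y$ to $\ft$. For $|\mu|\ge1$,
$$
|\nabla\phi|^2=\Big|\tau\,\frac{\mu}{|\mu|}+y'\Big|^2\le2\tau^2+2\tau\,\frac{\langle\mu,y\rangle}{|\mu|}=\frac{2\tau\,\phi}{|\mu|}.
$$
The derivatives of $\phi$ of order $l\ge2$ are $O(|\mu|^{1-l})$, hence $O(|\mu|^{-l/2})$. Every derivative of $e^{-2\phi}$ of order $l$ is therefore bounded by
$$
C\,|\mu|^{-l/2}\,(1+\phi)^{l/2}\,e^{-2\phi}\le C'\,|\mu|^{-l/2},
$$
with constants independent of $y$.

By (\ref{eqn:asymptotics N}), for $|\mu|\ge1$ we have $f_y=b\,e^{-2\phi}$, where $b$ does not depend on $y$ and is a symbol of order $M:=\deg p+(d-1)/2$. So the derivatives of $f_y$ of order $l$ are $O(|\mu|^{M-l/2})$, uniformly in $y$. On $|\mu|\le1$ they are uniformly bounded, because $N(2\tau|\mu|)$ is smooth and positive. Hence $\Delta^m f_y$ is bounded in $L^1(\ft)$ for every large $m$, and the Fourier transform satisfies
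$$
|\widehat{f_y}(\eta)|\le C_m\,|\eta|^{-2m}\qquad(\eta\neq0,\ |y|<\tau).
$$
Each $f_y$ is a Schwartz function. By Poisson summation, the function to be estimated is at most $V^{-1}\sum_\eta|\widehat{f_y}(\eta)|$ in modulus, where $\eta$ runs over the non-zero points of the dual lattice. This is bounded once $2m>\dim\ft$.
\end{proof}

\subsubsection{The proof}

\begin{proof}[Proof of Theorem \ref{thm:flat model}]
The summand of (\ref{eqn:series}) is the value at $\mu=\lambda+\delta$ of
$$
\frac{\varpi(\mu)^2}{N(2\tau|\mu|)}\int_G e^{-2\langle\mu,\Ad_g\xi\rangle}\,\dd g.
$$
This function of $\mu$ is non-negative, $W$-invariant, and zero on the walls. The regular elements of $\Lambda+\delta$ are the $w(\lambda+\delta)$, with $w\in W$ and $\lambda\in\Lambda_+$, each obtained once. With $p=\varpi^2$ we therefore have
$$
j(\xi)\,\Pi^\tau(x,x)=\frac1{|W|}\int_G\ \sum_{\mu\in\Lambda+\delta}f_{\Ad_g\xi}(\mu)\,\dd g.
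$$
By Proposition \ref{prop:poisson}, we may replace the sum by $V^{-1}\int_\ft$, at the cost of a function of $\xi$ that is smooth on $|\xi|\le\tau$. The Weyl integration formula on $\g$, followed by polar coordinates, gives
\begin{align*}
\int_G\int_\ft\frac{\varpi(\mu)^2\,e^{-2\langle\mu,\Ad_g\xi\rangle}}{N(2\tau|\mu|)}\,\dd\mu\,\dd g
&=C\int_\g\frac{e^{-2\langle\mu,\xi\rangle}}{N(2\tau|\mu|)}\,\dd\mu\\
&=C'\,k_d\!\left(\frac{|\xi|}{\tau}\right).
\end{align*}
Since $j$ is smooth and positive, the Theorem follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:log term}}

\begin{proof}
By Theorem \ref{thm:flat model}, $\Pi^\tau$ has no logarithmic term if and only if $(1-u)^d\,k_d(u)$ is smooth up to $u=1$.

For $d=1$ we have $N(s)=\cosh s$, and for $d=3$ we have $N(s)=\sinh s/s$. We use the classical integrals
$$
\int_0^{+\infty}\frac{\cosh ur}{\cosh r}\,\dd r=\frac{\pi}{2\cos(\pi u/2)},\qquad
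\int_0^{+\infty}\frac{\sinh ur}{\sinh r}\,\dd r=\frac\pi2\,\tan\frac{\pi u}{2}.
$$
The first is $k_1(u)$. Differentiating the second twice, we obtain
\begin{equation}\label{eqn:k3}
k_3(u)=\frac{\pi^3}{4\,u}\cdot\frac{\sin(\pi u/2)}{\cos^3(\pi u/2)}.
\end{equation}
In both cases $k_d$ is meromorphic at $u=1$, with a pole of order $d$. This proves one implication.

Conversely, suppose that $(1-u)^d\,k_d(u)$ is smooth up to $u=1$. Let $L:=\partial_u^2+\frac{d-1}{u}\,\partial_u$. For every integer $m\ge0$, (\ref{eqn:ode}) gives
$$
h_m(u):=\partial_uL^mk_d(u)=\int_0^{+\infty}r^{d+2m}\,\frac{N'(ur)}{N(r)}\,\dd r.
$$
By our assumption, as $u\rightarrow1$ the function $h_m$ is a polynomial in $(1-u)^{-1}$ plus $O(1)$.

On the other hand, by (\ref{eqn:asymptotics N}), uniformly for $r\ge1$ and $u\in[1/2,1]$,
$$
r^{d+2m}\,\frac{N'(ur)}{N(r)}=e^{-(1-u)\,r}\left[\sum_{l=-1}^{d+2m}c_l(u)\,r^l+O(r^{-2})\right],
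$$
with smooth coefficients $c_l$. Integrate over $r\ge1$. The terms with $l\ge0$ give a polynomial in $(1-u)^{-1}$ plus $O(1)$. The term with $l=-1$ gives $-c_{-1}(1)\log(1-u)+O(1)$. The remainder, and the integral over $r\le1$, are bounded. Hence $c_{-1}(1)=0$.

Now $c_{-1}(1)$ is the coefficient of $r^{-d-2m-1}$ in
$$
\frac{N'(r)}{N(r)}\sim1-\frac{d-1}{2r}+(\log A)'(r).
$$
Write the formal series $\log A$ as $\mathsf E+\mathsf O$, where $\mathsf E$ is even and $\mathsf O$ is odd in $s$. We have shown that the coefficient of $s^{-d-2m}$ in $\log A$ vanishes for all $m\ge0$. So $\mathsf E$ is a polynomial in $1/s$ if $d$ is even, and $\mathsf O$ is a polynomial in $1/s$ if $d$ is odd.

By (\ref{eqn:ode}) and (\ref{eqn:asymptotics N}), $e^{s}A(s)$ is a formal solution of
$$
v''=\left(1+\frac{(d-1)(d-3)}{4\,s^2}\right)v.
$$
By symmetry, so is $e^{-s}A(-s)$. Their Wronskian is constant, which means that
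\begin{equation}\label{eqn:wronskian}
A(s)\,A(-s)\,\big(1+\mathsf O'(s)\big)=e^{2\,\mathsf E(s)}\,\big(1+\mathsf O'(s)\big)=1.
\end{equation}

If $d$ is even, (\ref{eqn:wronskian}) shows that $\mathsf O'=e^{-2\mathsf E}-1$ converges for $s\neq0$. Then $A$ converges too, contradicting (\ref{eqn:coefficients}).

If $d$ is odd, the three factors on the left of (\ref{eqn:wronskian}) are polynomials in $1/s$, so they are constant. Thus $A_1=-(d-1)(d-3)/8=0$, and $d\in\{1,3\}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:embedding}}

Write the points of $Z:=SL_2(\C)$ as
$$
x=\begin{pmatrix}a&b\\c&v\end{pmatrix},\qquad a\,v-b\,c=1.
$$
On $Z_a:=\{a\neq0\}$ the functions $(a,b,c)$ are global coordinates, and on $Z_b:=\{b\neq0\}$ so are $(a,b,v)$. The fibres of $a:Z\rightarrow\C$ are copies of $\C^2$, except for the central one, which is $\C^*\times\C$.

We shall embed $Z_b$ in $\C^3$ by an explicit map. We then deform the embedding of $Z_a$ by fibrewise automorphisms until it nearly agrees with that map over a small annulus in the $a$-plane, and glue the two. The treatment of the central fibre is inspired by the Runge embeddings of $\C^*\times\C$ in $\C^2$ of Forstneri\v{c} and Wold \cite{fw}.

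\subsubsection{Approximation by automorphisms}

Let $Y:=\C^*\times\C^2$, with coordinates $(a,b,w)$. Let $\mathcal G$ be the group of holomorphic automorphisms of $Y$ that preserve $a$, and let $\mathcal A:=\C[a,a^{-1},b,w]$. The next Lemma is the argument of Anders\'en--Lempert \cite{al} and Forstneri\v{c}--Rosay \cite{fr}, with $a$ as a parameter. It uses two standard facts, for which see also \cite[Chapter 4]{fo17}.
\begin{enumerate}
\item Every polynomial vector field on $\C^2$ is a finite sum of holomorphic vector fields that are complete in complex time.
\item If $V=V_1+\cdots+V_m$, and $\theta^i$ is the flow of $V_i$, then $(\theta^1_{t/n}\circ\cdots\circ\theta^m_{t/n})^n$ converges as $n\rightarrow+\infty$ to the time-$t$ flow of $V$, locally uniformly on the domain of the latter.
\end{enumerate}

\begin{lem}\label{lem:AL}
Let $D\subseteq Y$ be open, and let $f$ be a locally uniform limit on $D$ of elements of $\mathcal A$. Let $D'\subseteq D$ be an open set on which the flow $\theta_t$ of $f\,\partial_w$ is defined, with values in $D$, for $0\le t\le t_0$. Then $\theta_{t_0}$ is a locally uniform limit on $D'$ of elements of $\mathcal G$.
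\end{lem}

\begin{proof}
Fix a compact set $K\subset D'$. Its trajectories form a compact subset of $D$. Let $p\in\mathcal A$ be close to $f$ on a compact neighbourhood of this set. By Gronwall's inequality, the time-$t_0$ flow of $p\,\partial_w$ is defined on $K$ and is close to $\theta_{t_0}$.

Expand $p$ in powers of $a$ and apply the first fact. Then $p\,\partial_w$ is a finite sum of fields $a^l\,V$, with $V$ complete on $\C^2$. Each of these is complete on $Y$, and its flow lies in $\mathcal G$. The second fact concludes the proof.
\end{proof}

Fix $R\ge2$, and set
$$
\ell:=8R^2,\qquad r:=\frac{1}{400\,R^3},
$$
$$
U:=\big\{x\in Z\,:\,r<|a|<4r,\ \ |b|,|c|,|v|<2R\big\}.
$$
On $U$ we have $|av|\le1/4$. Hence $|bc|\ge3/4$ and $|b|\ge3/(8R)$. It follows that
\begin{equation}\label{eqn:bounds on U}
|a\,v|\le\frac14,\qquad\Big|\frac{a\,\ell}{b}\Big|\le\frac14,\qquad|b\,v|<\frac\ell2\qquad\text{on }U.
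\end{equation}
Define a biholomorphism
$$
\Phi:Z_b\rightarrow\C\times\C^*\times\C,\qquad\Phi(x):=\Big(a,\;b,\;\frac vb+\frac{\ell}{b^2}\Big).
$$

\begin{prop}\label{prop:approximation}
There are biholomorphisms $\Psi_n:Z_a\rightarrow Y$ with first component $a$ such that $\Psi_n\rightarrow\Phi$ locally uniformly on $U$.
\end{prop}

\begin{proof}
For $s\in[0,1]$ and $t\in[0,\ell]$, define injective holomorphic maps
$$
\Phi_{s,t}:U\rightarrow Y,\qquad\Phi_{s,t}(x):=\Big(a,\;b,\;\frac vb-\frac{s}{a\,b}+\frac{t}{b^2}\Big).
$$
Then $\Phi_{0,\ell}=\Phi$. Also, $\Phi_{1,0}(x)=(a,b,c/a)$ is the restriction of a biholomorphism $Z_a\rightarrow Y$. Locally uniform limits of elements of $\mathcal G$ are stable under composition. So it suffices to pass from $\Phi_{1,0}$ to $\Phi_{0,\ell}$ by finitely many flows of the kind covered by Lemma \ref{lem:AL}.

First keep $s=1$ and let $t$ go from $0$ to $\ell$. This is the flow of $b^{-2}\,\partial_w$. At the point $\Phi_{1,t}(x)$ we have
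$$
1+a\,b\,w=a\,v+\frac{a\,t}{b},
$$
which has modulus at most $1/2$ by (\ref{eqn:bounds on U}). So the trajectories stay in $D:=\{|1+abw|<1\}$. On $D$,
$$
\frac1b=-a\,w\sum_{l\ge0}(1+a\,b\,w)^l
$$
locally uniformly. Hence $b^{-2}$ is a limit of elements of $\mathcal A$ on $D$, and the Lemma applies.

Next keep $t=\ell$ and let $s$ go from $1$ to $0$. This is the flow of $(ab)^{-1}\,\partial_w$. For $s_0\in[0,1]$, put $P_{s_0}:=b\,w+s_0/a\in\mathcal A$. At the point $\Phi_{s,\ell}(x)$ we have
$$
b\,P_{s_0}-\ell=b\,v+(s_0-s)\,\frac ba.
$$
If $|s-s_0|\le2Rr$, the last term has modulus at most $4R^2=\ell/2$. By (\ref{eqn:bounds on U}), for these values of $s$ the trajectories stay in $D_{s_0}:=\{|b\,P_{s_0}-\ell|<\ell\}$. On $D_{s_0}$,
$$
\frac1b=\frac{P_{s_0}}{\ell}\sum_{l\ge0}\Big(1-\frac{b\,P_{s_0}}{\ell}\Big)^l
$$
locally uniformly. So the Lemma applies on every $s$-interval of length at most $2Rr$, and finitely many of these cover $[0,1]$.
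\end{proof}

\subsubsection{The splitting theorem}

We shall use the following result (\cite[Theorem 4.1]{fo03}; see also \cite[Theorem 9.7.1]{fo17}). Closeness of maps refers to the uniform distance for a fixed Riemannian metric.

\begin{thm}[Forstneri\v{c}]\label{thm:splitting}
Let $K_1,K_2$ be compact subsets of a complex manifold $Z$. Assume that $K_1\cup K_2$ has a basis of Stein neighbourhoods, and that $\overline{K_1\setminus K_2}\cap\overline{K_2\setminus K_1}=\emptyset$. Let $U'$ be an open neighbourhood of $K_1\cap K_2$, and let $\eta>0$.

If an injective holomorphic map $\gamma:U'\rightarrow Z$ is sufficiently close to the identity, then there are injective holomorphic maps $\gamma_i$, from a neighbourhood of $K_i$ to $Z$ and $\eta$-close to the identity $(i=1,2)$, such that $\gamma\circ\gamma_2=\gamma_1$ near $K_1\cap K_2$.
\end{thm}

\subsubsection{The proof}

\begin{proof}[Proof of Theorem \ref{thm:embedding}]
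Let $K:=\{x\in Z:|a|,|b|,|c|,|v|\le R\}$. Since $R$ is arbitrarily large, it suffices to find an injective holomorphic map from the interior $K^\circ$ to $\C^3$. Indeed, such a map is a biholomorphism onto an open set, and it is bounded on relatively compact subsets of $K^\circ$.

The set $K$ is the intersection of $Z\subset\C^4$ with a closed polydisc, so it has a basis of Stein neighbourhoods. Put
$$
K_1:=K\cap\{|a|\le3r\}\subset Z_b,\qquad K_2:=K\cap\{|a|\ge2r\}\subset Z_a.
$$
These sets satisfy the hypotheses of Theorem \ref{thm:splitting}, and $K_1\cap K_2\subset U$. Fix an open set $U'$ with $K_1\cap K_2\subset U'\Subset U$.

By Proposition \ref{prop:approximation}, for large $n$ the map $\gamma:=\Phi^{-1}\circ\Psi_n$ is defined and injective on $U'$, and it tends to the identity uniformly there. Fix a large $n$, and let $\gamma_1,\gamma_2$ be given by Theorem \ref{thm:splitting}. We may take $\eta$ so small that
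$$
\gamma_1(K_1)\subset Z_b,\qquad\gamma_2(K_2)\subset Z_a,\qquad|a\circ\gamma_i-a|<\frac r2\ \text{ on }K_i.
$$
On $K_1\cap K_2$ we have $\Psi_n\circ\gamma_2=\Phi\circ\gamma\circ\gamma_2=\Phi\circ\gamma_1$. Hence
$$
F:=\begin{cases}\Phi\circ\gamma_1&\text{on }K^\circ\cap\{|a|<3r\},\\ \Psi_n\circ\gamma_2&\text{on }K^\circ\cap\{|a|>2r\}\end{cases}
$$
defines a holomorphic map $K^\circ\rightarrow\C^3$. It is injective on each of the two open sets.

The first component of $F$ differs from $a$ by less than $r/2$. So $F(x)=F(x')$ implies $|a(x)-a(x')|<r$. Then $x$ and $x'$ both lie in $\{|a|<3r\}$, or both lie in $\{|a|>2r\}$. In either case $x=x'$.
\end{proof}

\section{Proofs of the applications}

\subsection{Theorem \ref{thm:ramadanov}}

\begin{proof}[Proof of the first statement]
Let $G=\R^3/2\pi\mathbb Z^3$, and identify $\tilde G$ with $(\C^*)^3$ by $z_i=e^{\imath\vartheta_i-\xi_i}$. The domain in question is $\Omega^\tau$. It is bounded and strictly pseudoconvex, and its boundary is real-analytic and diffeomorphic to $G\times S^2$.

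The standard volume form of $\C^3$ is $z_1z_2z_3$ times an invariant one. By Lemma \ref{lem:fefferman} and (\ref{eqn:transformation}), Fefferman's measure is a constant multiple of
$$
|z_1z_2z_3|^{3/2}\,\sigma^\tau=e^{-2\langle\beta,\xi\rangle}\,\sigma^\tau,\qquad\beta:=\Big(\frac34,\frac34,\frac34\Big).
$$
For this measure the monomials $z^m$, $m\in\mathbb Z^3$, form an orthogonal basis of the Hardy space, with $\|z^m\|^2=N(2\tau|m+\beta|)$. Thus the Szeg\H{o} kernel is
$$
\Pi(z,z)=C\,e^{2\langle\beta,\xi\rangle}\sum_{\mu\in\mathbb Z^3+\beta}\frac{e^{-2\langle\mu,\xi\rangle}}{N(2\tau|\mu|)}.
$$
By Proposition \ref{prop:poisson}, the sum is a constant multiple of $k_3(|\xi|/\tau)$ plus a function smooth up to the boundary. By (\ref{eqn:k3}), there is no logarithmic term.

It remains to show that the boundary is nowhere spherical. In logarithmic coordinates it is the homogeneous tube $\{|\Im\zeta|=\tau\}$. Near any of its points, it is therefore equivalent to
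$$
\Im w=\frac{|y|^2}{2\tau}+\frac{|y|^4}{8\tau^3}+O(|y|^6),\qquad y=\Im z,\quad(z,w)\in\C^2\times\C.
$$
With $Q:=z_1^2+z_2^2$ we have $4\,|y|^2=2\,|z|^2-Q-\overline Q$. Adding a polynomial in $z$ to $w$ removes the pluriharmonic terms of degree at most four. Adding a cubic term to $z$ removes the terms of bidegree $(3,1)$ and $(1,3)$. We arrive at
$$
\Im w=\frac{|z|^2}{4\tau}+\frac{2\,|z|^4+|Q|^2}{64\,\tau^3}+O(|z|^6).
$$
The Chern--Moser tensor at the origin is the trace-free part of the term of bidegree $(2,2)$ \cite{cm}. It vanishes if and only if that term is divisible by $|z|^2$. But $z_1\bar z_1+z_2\bar z_2$ is an irreducible polynomial in $(z,\bar z)$ that divides neither $Q$ nor $\overline Q$. So the tensor is non-zero, and the boundary is not spherical at the given point.
\end{proof}

\begin{proof}[Proof of the second statement]
Let $G=SU(2)$ and $\tau'>\tau$. By Theorem \ref{thm:embedding}, there is an injective holomorphic map $F:\Omega^{\tau'}\rightarrow\C^3$. For any such $F$, the domain $F(\Omega^\tau)$ is bounded and strictly pseudoconvex. Its boundary is real-analytic and diffeomorphic to $S^3\times S^2$.

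Let $\Theta$ be a biinvariant holomorphic volume form on $SL_2(\C)$. Since $\Omega^{\tau'}$ is simply connected, we can write
$$
F^*(\dd z_1\wedge\dd z_2\wedge\dd z_3)=e^{h}\,\Theta
$$
with $h$ holomorphic. By Lemma \ref{lem:fefferman} and (\ref{eqn:transformation}), Fefferman's measure pulls back to a constant multiple of $|e^{3h/4}|^2\,\sigma^\tau$. So $f\mapsto e^{3h/4}\,(f\circ F)$ is a constant multiple of a unitary map between the two Hardy spaces. The Szeg\H{o} kernel $\Pi$ of $F(\Omega^\tau)$ therefore satisfies
$$
\Pi\big(F(x),F(x)\big)=C\,\big|e^{-3h(x)/4}\big|^2\,\Pi^\tau(x,x).
$$
By Theorem \ref{thm:log term}, it has no logarithmic term.

If $X^\tau$ were spherical at one point, it would be spherical everywhere, by homogeneity. Being simply connected, it would then admit a local CR diffeomorphism to $S^5$, namely the developing map \cite{bush}. By compactness this would be a covering, hence a diffeomorphism. But $S^3\times S^2$ is not diffeomorphic to $S^5$.
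\end{proof}

\subsection{Theorem \ref{thm:morimoto nagano}}

\begin{proof}
By the results of \cite{mn} and \cite{is13} stated in the Introduction, every such hypersurface is equivalent to $S^{2n-1}$ or to some $M^3_t$.

Conversely, fix $t>1$. By \S\ref{sctn:example}, $M^3_t$ is the hypersurface $X^\tau\subset SL_2(\C)$ with $\cosh2\tau=t$. It is compact, connected, simply connected, real-analytic, and homogeneous under $SU(2)\times SU(2)$. Theorem \ref{thm:embedding}, applied to a larger tube, embeds it in $\C^3$ as a real-analytic hypersurface.
\end{proof}

\end{document}
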